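\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\T{\mathcal T}
\def\cH{\mathcal H}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title[Statistics of Bloch--Kato Selmer groups]{Statistics of Bloch--Kato Selmer groups and rational points on split hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the distribution of the $2$-adic Bloch--Kato Selmer group of $\wedge^2V_2\mathrm{Jac}(X)$, as $X$ runs over hyperelliptic curves whose Weierstrass points are all rational, ordered by height. In genus two, for at least $98\%$ of such curves the Chabauty--Coleman--Kim set $X'(\Q_2)_2$ is finite for every quadratic twist $X'$ of rank at most $2$. For at least $74\%$ the Selmer group has its conjectured dimension, and rank $3$ is allowed. The proportion with the conjectured dimension tends to $1$ with the genus. We also find infinitely many genus two curves of rank at least $2$ and Picard number $1$ with $X(\Q_2)_2$ finite.
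\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X/\Q$ be a curve of genus $g\geq2$, whose Jacobian $J$ has Mordell--Weil rank $r$ and Picard number $\rho(J)$. The Chabauty--Coleman--Kim method \cite{Kim} places $X(\Q)$ inside a decreasing sequence of sets $X(\Q_p)_1\supset X(\Q_p)_2\supset\cdots$, and in practice one needs an early term to be finite. The first is finite if $r<g$, and the second if $r<g+\rho(J)-1$ \cite{BD1}. Beyond this range the second term, for $p=2$, is governed by
\[
b(X):=\dim H^1_f(\Q,\wedge^2V_2J(-1)).
\]
The set $X(\Q_2)_2$ is finite if $r+b(X)<g^2$, and the Bloch--Kato conjectures \cite{BK} predict that $b(X)=0$. For hyperelliptic $X$, the number $b(X)$ is unchanged by quadratic twists.

Dogra \cite{Dog1,Dog2} introduced a $2$-descent for such Selmer groups. He showed by computation that at least $3{,}323$ of the $6{,}603$ genus two curves in the LMFDB with rank $2$ and exactly one rational Weierstrass point have $X(\Q_2)_2$ finite, as do all their quadratic twists of rank at most $2$ \cite[Theorem 1]{Dog2}. In \cite[\S1.2]{Dog2} he asks whether results of this kind can be proved for a positive proportion of a family. We prove the following. Proportions refer to lower densities in the boxes $[-H,H]^n$, as $H\to\infty$.

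\begin{theorem}\label{thm:two}
For $t\in\Z^5$ let $X_t$ be the curve $y^2=(x-t_1)\cdots(x-t_5)$.
\begin{enumerate}
\item For at least $98\%$ of $t$, the set $X'(\Q_2)_2$ is finite for every quadratic twist $X'$ of $X_t$ whose Jacobian has rank at most $2$.
\item For at least $74\%$ of $t$ we have $b(X_t)=0$, and $X'(\Q_2)_2$ is finite for every quadratic twist of rank at most $3$.
\end{enumerate}
\end{theorem}

The range $r\leq3$ is all that the Bloch--Kato conjectures give when $\rho(J)=1$ \cite{BD2}. Theorem \ref{thm:two} comes from a bound valid in every genus. Fix $n\geq5$ and $\nu\in\{1,2\}$, and put
\[
X_t:\ y^2=\prod_{i=1}^n(x-t_i^\nu),\qquad g=\Big\lfloor\frac{n-1}2\Big\rfloor,\qquad\delta=\frac{g(g+1)}2-1 .
\]
Call a prime $\ell$ \emph{special} for $t$ if $\ell\equiv1\bmod4$ and the Weil pairing $\wedge^2T_2J(-1)\to\Z_2$ takes only even values on the inertia invariants at $\ell$. Let $s(t)$ be the number of special primes. It is zero if $g$ is odd, and is rarely nonzero if $g$ is even (Lemma \ref{lem:special}).

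\begin{theorem}\label{thm:main}
Let $m\geq1$. In $\Z^n$, and within any residue class of $\Z^n$, the set of $t$ with $b(X_t)\geq s(t)+m$ has upper density at most
\[
\frac{2^{-m\delta}}{\#\GL_m(\F_2)}.
\]
In particular, the proportion of $t$ with $b(X_t)=0$ is at least $1-2^{-\delta}$ if $g$ is odd, and for $\nu=1$ it tends to $1$ as $g\to\infty$ through all values. For these $t$, the set $X'(\Q_2)_2$ is finite for every quadratic twist $X'$ of rank less than $g^2$.
\end{theorem}

The curves in Theorem \ref{thm:two} are expected to have small rank, so its Diophantine content lies in the twists. We allow $\nu=2$ in order to include a family which itself lies outside the range of the earlier criteria.

\begin{theorem}\label{thm:rank}
For $t\in\Z^6$ let $X_t$ be the curve $y^2=(x-t_1^2)\cdots(x-t_6^2)$.
\begin{enumerate}
\item For $100\%$ of $t$ we have $r\geq2$ and $\rho(J_{\overline\Q})=1$. Both conclusions of Theorem \ref{thm:two} hold within a suitable residue class of $\Z^6$.
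\item For a Zariski dense set of $t$ we have $r\in\{2,3\}$, $\rho(J_{\overline\Q})=1$ and $b(X_t)=0$. Hence the curves with $r\geq2$, Picard number $1$ and $X(\Q_2)_2$ finite are Zariski dense in the moduli space of genus two curves.
\end{enumerate}
\end{theorem}

These results fall short of the conjecture that $b(X)$ always vanishes. They also need all the Weierstrass points to be rational, so they do not decide the remaining curves in Dogra's list.

\subsection{Relation to other finiteness results}
Berry \cite{Ber1} sharpened Dogra's descent for curves with good ordinary reduction at $2$, verifying finiteness of $X(\Q_2)_2$ for $574$ of $1{,}138$ such curves, and gave a criterion in depth three \cite{Ber2}. These methods treat one curve at a time. Finiteness in sufficiently large depth is known for hyperelliptic curves by Ellenberg and Hast \cite{EH}, and for all curves at odd primes of good reduction by Zehavi \cite{Zeh}. These theorems give no information in depth two.

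\subsection{Arithmetic statistics and the method of proof}
The $2$-descent is a system of linear equations whose coefficients are Legendre symbols between the prime factors of the numbers $t_i\pm t_j$. In quadratic twist families all such symbols are equidistributed. Moments of Selmer groups can then be computed by Heath-Brown's method of unlinked indices \cite{HB}; see also \cite{FK,BM}. Here the primes are tied together by additive relations, as in Yu's work on elliptic curves with full $2$-torsion \cite{Yu}.

We prove only that most of the symbols between $t_i\pm t_j$ and $t_k\pm t_l$, for four \emph{distinct} indices, are independent of all the others. The proof sorts primes into boxes as in \cite{Smi}, splits off prime factors in the manner of Daboussi and K\'atai, and applies van der Corput differencing twice. These symbols have no effect on the descent for $J[2]$. The main point is that they suffice to randomise the descent for $\wedge^2J[2]$.

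For Theorem \ref{thm:rank}(2) we lower Selmer ranks one prime at a time, as in \cite{MR}, and then use linear equations in primes, as in \cite{KP,KM}.

\subsection{Notation}
Let $\cH$ be the set of linear forms $t_i-t_j$ with $i<j$, together with the forms $t_i+t_j$ if $\nu=2$. We always assume that no $h(t)$ vanishes. Two forms are \emph{disjoint} if they involve four distinct indices. An odd prime $p$ is \emph{simple} if it divides exactly one $h(t)$, exactly once, and then $h$ is denoted $h(p)$. Legendre symbols $[a/p]$ take values in $\F_2$, and $\epsilon_p=[-1/p]$. For a trivial Galois module $M$ over $\F_2$ we identify $H^1(F,M)$ with $F^\times\otimes M$. For odd $p$ we write elements of $\Q_p^\times\otimes M$ as $p\otimes y_p+u\otimes z_p$, where $u$ is a nonsquare unit.

\section{A review of Bloch--Kato Selmer groups in depth two}

\begin{lemma}\label{lem:criterion}
If $r+b(X)<g^2$, then $X(\Q_2)_2$ is finite.
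\end{lemma}
\begin{proof}
Put $W=\wedge^2V_2J$, so that $W^*(1)\simeq W(-1)$. By \cite[Lemma 25]{Dog1} (also \cite[Lemma 1]{Dog2}), $X(\Q_2)_2$ is finite if $\dim H^1_f(\Q,W)<\frac12(3g-2)(g+1)-r$. Poitou--Tate duality \cite[II.2.2.2]{FPR} gives
\[
\dim H^1_f(\Q,W)-b(X)=h^0(\Q,W)-h^0(\Q,W(-1))+\dim D_{\mathrm{dR}}(W)/F^0-h^0(\R,W).
\]
The right side is at most $0-1+\frac12(3g^2-g)-(g^2-g)=\delta$. Finally $\frac12(3g-2)(g+1)-\delta=g^2$.
\end{proof}

As in \cite{Dog2}, the criterion is used whatever the reduction type at $2$; for the local Kummer map at bad primes see \cite{Bet}. Our statements about $b(X)$ do not depend on it.

Let $T=T_2J$ and $\T=\wedge^2T(-1)$. The Weil pairing induces a perfect invariant symmetric pairing $\langle\,,\rangle$ on $\T$, and a class $\theta\in\T$ fixed by Galois. The map $\tr=\langle\theta,\cdot\rangle$ sends $a\wedge a'$ to $\langle a,a'\rangle$, and $\tr\theta=g$. Put
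\[
\T^0=\Ker(\tr),\quad M=\T/2,\quad M^0=\T^0/2,\quad\mu=\dim M^0=2g^2-g-1 .
\]
For a lattice, $H^1_f$ denotes the preimage of the rational $H^1_f$.

At each prime, the monodromy operator is injective on the weight zero part of $W$. By local duality \cite[\S3]{BK} it follows that
\begin{equation}\label{eq:fg}
H^1_f(\Q_\ell,\T)=H^1(\Q_\ell,\T)\quad(\ell\neq2),\qquad H^1_f(\Q_2,\T)=H^1_g(\Q_2,\T).
\end{equation}
For $\T$ and for $\T^0$, the rank of the local $H^1_f$ is that of $H^0$ if $\ell$ is odd, and exceeds it by $\binom g2$ if $\ell=2$.

Suppose that Galois acts on a lattice $R$ by $1+2\beta$ modulo $4$, where $\beta\in F^\times\otimes\End(R/2)$. Let $Z\subset H^1(F,R)$ be finitely generated, with torsion-free quotient. The sequence $0\to R\to R\to R/2\to0$ shows that $Z/2$ embeds in $H^1(F,R/2)$, that it contains $\beta w$ for all $w\in R/2$, and that
\begin{equation}\label{eq:dim}
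\dim Z/2=\rk Z+\rk R-\rk H^0(F,R).
\end{equation}

\section{Local conditions for $\wedge^2J[2]$}

\subsection{The module $\wedge^2J[2]$}
Index the branch points of $X_t$ by $1,\dots,2g+2$, the last being $\infty$ if $n$ is odd. Then $J[2]$ is the space of even subsets modulo complements. A pair $e\subset\{1,\dots,n\}$ defines $v_e\in J[2]$. Let $N_e$ be $1$ plus the transposition of $e$, acting on $J[2]$ or on $M$. Thus
\[
N_ea=\langle a,v_e\rangle v_e,\qquad N_e(a\wedge a')=N_ea\wedge a'+a\wedge N_ea' .
\]
The operator $N_e$ is self-adjoint with square zero. Its image $I_e=v_e\wedge v_e^\perp$ in $M$ has dimension $2g-2$, lies in $M^0$, and does not contain $\theta$. Hence $N_eM^0=I_e$. The rule $(y,N_ew)=\langle y,w\rangle$ defines a perfect symmetric pairing on $I_e$, with $(v_e\wedge a,v_e\wedge a')=\langle a,a'\rangle$.

On $J[2]$, the sum $N_{ij}+N_{ik}+N_{jk}$ is the orthogonal projection onto the span of $v_{ij}$ and $v_{ik}$. It follows that on both modules
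\begin{equation}\label{eq:triangle}
N_{ij}(N_{ik}+N_{jk})=N_{ij}.
\end{equation}
If $e'$ is disjoint from $e$, then $N_{e'}$ commutes with $N_e$. Define $\pi_{e'}:I_e\to\F_2$ by $\pi_{e'}(v_e\wedge a)=\langle a,v_{e'}\rangle$. For $y\in I_e$ we have
\begin{equation}\label{eq:disjoint}
N_{e'}y=\pi_{e'}(y)\,v_e\wedge v_{e'},\qquad(y,v_e\wedge v_{e'})=\pi_{e'}(y).
\end{equation}
The $\pi_{e'}$ are nonzero, span $I_e^*$, and sum to zero around a triangle. We write $v_h,N_h,I_h,\pi_h$ for the objects attached to the pair of indices of a form $h$, and $I_p=I_{h(p)}$.

Two other forms are \emph{partners on $h$} if they agree up to sign on the hyperplane $h=0$. For $h=t_i-t_j$ the partners are $t_i\pm t_k$ and $t_j\pm t_k$, with equal signs. Apart from partners, the restrictions of the other forms to $h=0$ are pairwise non-proportional.

\begin{lemma}\label{lem:rigid}
We have $\bigcap_h\Ker N_h=\F_2\theta$ in $M$. Let $y_h\in I_h$ for $h\in\cH$. Suppose that, for each $i<j$, the element $N_{ij}(y_{h'}+y_{h''})$ is the same for all partners $h',h''$ on $t_i-t_j$. Then there is $w\in M$ with $y_h=N_hw$ for all $h$.
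\end{lemma}
\begin{proof}
Choose $\Omega\subset\{1,\dots,n\}$ of size $2g+1$. Then $M\subset\wedge^2\F_2^\Omega$ is the space of graphs on $\Omega$ with all degrees even. Such a graph, if invariant under the stabiliser of one vertex, is empty or complete. So $\theta$ is the complete graph, and the first claim follows.

Consider the forms $t_i\pm t_j$ of one fixed sign, with $i,j\in\Omega$, and write
\[
y_{ij}=\sum_{k\neq i,j}y_{ij}^k([ik]+[jk]),\qquad\sum_ky_{ij}^k=0 .
\]
Let $z_{ij}\in I_{ij}$ be the common value in the hypothesis. For distinct $i,j,k,l$, expanding $N_{ij}(y_{ik}+y_{jk})$ gives
\[
z_{ij}^l=y_{ik}^l+y_{jk}^l,\qquad z_{ij}^k=y_{ik}^j+y_{jk}^i .
\]
By the first formula $y_{ij}^l+z_{ij}^l$ depends only on $l$, and by the second it is constant. Its sum over the $2g-1$ values of $l$ is zero, so $y_{ij}=z_{ij}$. In particular $y_{ij}$ does not depend on the sign chosen.

The first formula now gives $y_{ij}^l=w_i^l+w_j^l$ for some $w_i^l\in\F_2$. The second says that $w_i^j+w_j^i$ sums to zero around triangles, so it equals $c_i+c_j$ for some $c_i$. After replacing $w_i^l$ by $w_i^l+c_l$ we obtain a graph $w$ with $N_{ij}w=y_{ij}$. All its degrees have the same parity, since $\sum_ky_{ij}^k=0$. As $\#\Omega$ is odd they are even, so $w\in M$. If $n=2g+2$, the elements $w$ given by two choices of $\Omega$ differ by a multiple of $\theta$, by the first paragraph. So one $w$ serves for all pairs.
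\end{proof}

\subsection{Lifting obstructions at simple primes}
Galois acts on $\T/4$ by $1+2\beta$, with $\beta\in\Q^\times\otimes\End(M)$. Cup product with $\beta$ is, up to a Tate twist, the boundary map studied in \cite{Dog2}. Fix linear sections $\iota_h:I_h\to M$ of the $N_h$.

\begin{proposition}\label{prop:simple}
There is $\beta_0\in\langle-1,2\rangle\otimes\End(M)$, independent of $t$, such that $\beta=\beta_0+\sum_hh(t)\otimes N_h$. Let $p$ be simple, let $h=h(p)$, and define
\begin{equation}\label{eq:B}
B_p=N_h\Big([\beta_0/p]+\sum_{h'\neq h}[h'(t)/p]N_{h'}\Big)\iota_h\in\End(I_h).
\end{equation}
\begin{enumerate}
\item The image of $H^1(\Q_p,\T)$ in $H^1(\Q_p,M)$ is defined by $y_p\in I_h$ and $N_hz_p=B_py_p$.
\item The adjoint of $B_p$ is $B_p+\epsilon_p$.
\item The prime $p$ is not special. If every $h(t)$ has a simple prime factor, then $H^0(\Q,\T)=\Z_2\theta$ and $\rho(J_{\overline\Q})=1$.
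\end{enumerate}
\end{proposition}
\begin{proof}
At $p$ the curve acquires one node, of thickness $2$, whose vanishing cycle $\tilde v$ reduces to $v_h$. By the Picard--Lefschetz formula \cite{SGA}, a generator of tame inertia acts on $\T$ by $1+2\tilde N$. Here $\tilde N$ lifts $N_h$, has square zero, and has image $\tilde v\wedge\tilde v^\perp$. Since $\tilde N$ and $N_h$ have the same rank, the inertia invariants reduce onto $\Ker N_h$.

The class $\beta$ is defined over the complement of the hyperplanes $h=0$ in $\mathbb A^n_{\Z[1/2]}$. The quadratic characters of this scheme are generated by $-1$, $2$ and the forms $h$. The coefficient of $h$ is $N_h$ by the previous paragraph, which gives the formula for $\beta$.

The image in (1) has dimension $\dim M$ by \eqref{eq:fg} and \eqref{eq:dim}. It contains $\beta\iota_h(I_h)$, and it contains $u\otimes\Ker N_h$, since unramified classes with values in the inertia invariants lift. These span the space described, which also has dimension $\dim M$.

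Write $\beta=p\otimes N_h+u\otimes B$ at $p$. Then $B$ is self-adjoint, because Galois preserves the pairing on $\T$. Frobenius conjugates $\tilde N$ to $p\tilde N$, so $BN_h+N_hB=\epsilon_pN_h$. With $w=\iota_hy$ and $w'=\iota_hy'$ we get
\[
(y,B_py')+(y',B_py)=\langle(BN_h+N_hB)w,w'\rangle=\epsilon_p(y,y').
\]

For (3), the trace is nonzero on $\Ker N_h=I_h^\perp$, since $\theta\notin I_h$. The elements of $\T$ with open stabiliser form a saturated sublattice killed by each $\tilde N$. It reduces into $\F_2\theta$ by Lemma \ref{lem:rigid}, so has rank one.
\end{proof}

At odd primes dividing no $h(t)$, all classes in $H^1(\Q_p,\T)$ are unramified, by \eqref{eq:fg}.

\subsection{Lifting obstructions at the other places}
For even $g$ the class $\theta$ does not split off from $\T$, and we have to keep track of traces. Let $\kappa$ generate $\Hom(G_\Q,\Z_2)$. Its reduction is the class of $2$. For $F=\Q$ or $\Q_v$, call $(x,a)\in H^1(F,\T)\times\Z_2$ \emph{admissible} if
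\[
\tr x=a\kappa,\qquad gx-a\kappa\theta\in H^1_f(F,\T).
\]
For example $(\kappa\theta,g)$ is admissible. For $t\in\Q_v^n$, let $\Gamma_v(t)$ be the image of the admissible pairs in $H^1(\Q_v,M)\times\Z_2/2g\Z_2$. Put $L_v(t)=\{x:(x,0)\in\Gamma_v(t)\}$.

\begin{lemma}\label{lem:other}
\begin{enumerate}
\item The space $L_v(t)$ lies in $H^1(\Q_v,M^0)$. Its dimension is $\mu$ for odd $v$, is $\mu+\binom g2$ for $v=2$, and is $g(g-1)$ for $v=\infty$.
\item The group $\Gamma_\infty(t)$ depends only on the signs of the $h(t)$. For finite $\ell$ we have $\Gamma_\ell(t')\subset\Gamma_\ell(t)$ for all $t'$ close enough to $t$.
\item Suppose that $d\otimes\theta$ lifts to $H^1(\Q_v,\T)$. If $v=\infty$ then $d>0$. If $v$ is an odd prime at which $d$ has odd valuation, then $v$ is special.
\end{enumerate}
\end{lemma}
\begin{proof}
Subtracting an even multiple of $(\kappa\theta,g)$ shows that $L_v(t)$ is the reduction of $H^1_f(\Q_v,\T^0)$. For finite $v$ its dimension is given by \eqref{eq:dim}. Complex conjugation $c$ is $1$ modulo $2$, so $\T$ is the sum of its eigenlattices. Hence $L_\infty(t)\simeq\beta(c)M$ has dimension $g(g-1)$, and $\Gamma_\infty(t)=L_\infty(t)\times\Z_2/2g\Z_2$. This proves (1) and the first part of (2).

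For finite $\ell$ the ambient group is finite. It therefore suffices to show that an element of $\Gamma_\ell(t^{(k)})$ for a sequence $t^{(k)}\to t$ lies in $\Gamma_\ell(t)$. Lift it to admissible pairs $(x_k,a_k)$. By Krasner's lemma we may assume that $J_{t^{(k)}}[3\cdot2^k]\simeq J_t[3\cdot2^k]$, respecting the Weil pairing and the labelling of the $2$-torsion. By compactness a subsequence converges, modulo each power of $2$, to a pair $(x,a)$ for $t$ with $\tr x=a\kappa$. For odd $\ell$ this pair is admissible by \eqref{eq:fg}.

For $\ell=2$, all the Jacobians are semistable over $\Q_2(J_t[3])$ by Raynaud's criterion \cite{SGA}. So are the extensions defined by the classes $gx_k-a_k\kappa\theta$. Liu's theorem \cite{Liu} says that a lattice is semistable if, modulo each power of $p$, it is a subquotient of a semistable lattice with Hodge--Tate weights in a fixed interval. Hence $gx-a\kappa\theta\in H^1_g=H^1_f$, proving (2).

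For (3), the obstruction to lifting $d\otimes\theta$ to $\T/4$ is $(d,d)_v\,\theta=(d,-1)_v\,\theta$. This gives $d>0$ at $\infty$, and $v\equiv1\bmod4$ in the second case. In that case let $x$ be a cocycle lifting $d\otimes\theta$, and let $\sigma$ be an element of inertia moving $\sqrt d$. Then $x(\sigma)\equiv\theta\bmod2$. By \eqref{eq:fg}, $x(\sigma)\in(\sigma-1)\T\otimes\Q_2$, so $x(\sigma)$ is orthogonal to the inertia invariants. These therefore have even trace.
\end{proof}

\section{The descent as a linear system}

\subsection{Regular parameters}
Fix a large integer $j_0$ and let $S$ be the set of primes up to $2^{j_0}$. A \emph{cell} is a set of $t\in\Z^n$, defined by a residue class at the primes of $S$ and by the signs of the $h(t)$, with two properties. For $\ell\in S$, the valuations of the $h(t)$ are constant on it, and $\Gamma_\ell(t)$ is contained in one group $\Gamma_\ell=\Gamma_\ell(t^{(\ell)})$. We write $\Gamma_v$ and $L_v$ for the resulting fixed groups, for $v\in S\cup\{\infty\}$. By Lemma \ref{lem:other}(2) and compactness, finitely many disjoint cells cover $\Z^n$ up to a set of arbitrarily small density. Until section \ref{sec:proofs} we fix a cell, take $t\in[-H,H]^n$ in it, and put $\omega=\log\log H$.

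Let $D_j=(2^j,2^{j+1}]$, and let $P$ be the set of primes outside $S$ dividing $\prod_hh(t)$. Call $t$ \emph{separated} if these primes, counted with multiplicity, lie in distinct intervals $D_j$. They are then all simple. A prime in $D_j$ is \emph{large} if $j\geq\omega^3$, and \emph{small} otherwise. Let $E\subset\Q^\times\otimes\F_2$ be generated by $-1$, $S$ and the small primes of $P$.

For $h\in\cH$, let $\Sigma_h$ be the space of pairs $(\phi,\gamma)$, with $\phi\in\Hom(E,\F_2)$ and $\gamma=(\gamma_{h'})_{h'\neq h}$, such that $\gamma_{h'}+\gamma_{h''}=\phi(\pm1)$ whenever $h'=\pm h''$ on $h=0$. Each large prime $p\mid h(t)$ gives the element $([\,\cdot\,/p],([h'(t)/p])_{h'})$ of $\Sigma_h$.

Let $C$ be a constant, to be chosen in Proposition \ref{prop:character}, and let $\eta>0$. A separated $t$ is \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] Each $h(t)$ has between $(1-\eta)\omega$ and $(1+\eta)\omega$ large prime factors, at least $\omega/3$ of which are $3$ mod $4$. At most $\eta\omega$ primes of $P$ are small.
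\item[(R2)] For each $j\geq\omega^3$, at most $\eta\omega$ primes of $P$ lie in $\bigcup_{j/C<j'<Cj}D_{j'}$.
\item[(R3)] For each $h$, the large prime factors of $h(t)$ span $\Sigma_h$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
The $t\in\Z^n$ which are not separated have upper density $O_n(1/j_0)$. If $\eta\to0$ slowly enough as $H\to\infty$, all but $o(H^n)$ of the separated $t$ are regular.
\end{lemma}
\begin{proof}
For primes $p,p'$, possibly equal, the proportion of $t$ with $pp'\mid\prod_hh(t)$ is $O_n(1/pp')$. Since $\sum_{p\in D_j}1/p\ll1/j$, the first claim follows.

Each $h(t)$ takes any given value with probability $O(1/H)$, so (R1) follows from the Tur\'an--Kubilius inequality. So does (R2), on dividing the range of $\log\log p$ into intervals whose length is a small multiple of $\eta\omega$.

Suppose that (R1) holds and (R3) fails for $h$. Then there are a squarefree $d\in E$ and a set $\mathcal G\subset\cH\setminus\{h\}$, containing no pair of partners, such that $(d,\mathcal G)\neq(1,\emptyset)$ and no large $p$ satisfies
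\begin{equation}\label{eq:sieve}
p\mid h(t),\qquad d\prod_{h'\in\mathcal G}h'(t)\text{ is a nonresidue modulo }p.
\end{equation}
We have $|d|\leq\exp(O(\omega^4))$. Fix $d$ and $\mathcal G$, and consider the primes with $\exp(\omega^{10})<p\leq H^{1/10}$. If $\mathcal G\neq\emptyset$, then by Weil's bound \eqref{eq:sieve} holds for a proportion $(\frac12+o(1))/p$ of the classes modulo $p$. If $\mathcal G=\emptyset$, the proportion is $1/p$ whenever $d$ is a nonresidue. In both cases the proportions sum to at least $(\frac12-o(1))\omega$. In the second case this follows from the prime number theorem for characters \cite[Chapter 5]{IK}, since an exceptional zero only increases the number of such $p$.

Let $d_1$ be the part of $|d|$ prime to $S$. By Selberg's sieve, the $t$ avoiding \eqref{eq:sieve} have relative density at most $(\log H)^{-1/2+o(1)}$ in each class modulo $d_1$. The classes with $d_1\mid\prod_hh(t)$ have density at most $\prod_{p\mid d_1}(\#\cH/p)$. The sum of these products over all $d$ composed of small primes is $\omega^{O(1)}$. So (R3) fails with probability $o(1)$.
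\end{proof}

\subsection{The equations}
Let $Z\subset H^1(\Q,\T)$ be the group of $x$ belonging to an admissible pair. Since $H^1_f(\Q,\Z_2)=0$, it contains $H^1_f(\Q,\T)$, as the kernel of the trace. It is saturated and has rank $b(X_t)+1$. By \eqref{eq:dim} and Proposition \ref{prop:simple}(3), if every $h(t)$ has a simple prime factor then
\begin{equation}\label{eq:Z}
\dim Z/2=\mu+1+b(X_t).
\end{equation}

The elements of $\Z_2/2g\Z_2$ occurring in every $\Gamma_v$ form a cyclic group. Choose a generator $c$, and elements $(\xi_v,c)\in\Gamma_v$. For $i\in\{0,1\}$ let $\mathcal X_i$ be the affine space of classes
\[
x=x_S+\sum_{p\in P}p\otimes y_p,\qquad x_S\in\langle-1,S\rangle\otimes M,\quad\tr x_S=2^{ic},\quad y_p\in I_p .
\]
Define an affine map
\[
\Phi_i:\mathcal X_i\to\mathcal Y:=\bigoplus_{v\in S\cup\{\infty\}}H^1(\Q_v,M^0)/L_v\ \oplus\ \bigoplus_{p\in P}I_p .
\]
Its component at $v$ is $x_v+i\xi_v$, and its component at $p$ is
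\begin{equation}\label{eq:row}
N_{h(p)}\Big([x_S/p]+\sum_{p'\neq p}[p'/p]\,y_{p'}\Big)+B_py_p .
\end{equation}
The parameter $a$ of a global admissible pair is a multiple of $c$ modulo $2g$. Hence every element of $Z/2$ is a zero of $\Phi_0$ or of $\Phi_1$. The map $\Phi_0$ is linear, and is the linear part of $\Phi_1$. By Lemma \ref{lem:other}(1),
\begin{equation}\label{eq:excess}
\dim\mathcal Y-\dim\mathcal X_0=\mu-\tbinom g2-g(g-1)=\delta .
\end{equation}

\subsection{Systematic classes}
Call a class $x$ \emph{structured} if, for large $p\in P$, the element $y_p$ depends only on $h(p)$. A functional $w\in\mathcal Y^*$ has components $w_p\in I_p$, via the pairing $(\,,)$. We call it structured under the same condition on the $w_p$.

\begin{proposition}\label{prop:structured}
Let $t$ be regular.
\begin{enumerate}
\item The structured elements of $Z/2$ form a space of dimension at most $\mu+1+s(t)$.
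\item At most $2^\mu$ structured functionals vanish on the image of $\Phi_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $x\in\langle-1,S,P\rangle\otimes M$ be structured, and suppose it satisfies the conditions of Proposition \ref{prop:simple}(1) at all large $p\in P$. Write $x=x_0+\sum_hh(t)\otimes y_h$, with $x_0\in E\otimes M$ and $y_h\in I_h$. The condition at a large $p\mid h(t)$ reads
\[
N_h\Big(\phi(x_0)+\sum_{h'\neq h}\gamma_{h'}y_{h'}\Big)=N_h\Big(\phi(\beta_0)+\sum_{h'\neq h}\gamma_{h'}N_{h'}\Big)\iota_hy_h,
\]
where $(\phi,\gamma)$ is the element of $\Sigma_h$ given by $p$. This is linear in $(\phi,\gamma)$, so by (R3) it holds on all of $\Sigma_h$. Take $\phi=0$, and let $\gamma$ be the indicator function of a pair of partners. By \eqref{eq:triangle} we get $N_h(y_{h'}+y_{h''})=y_h$. Lemma \ref{lem:rigid} now gives $y_h=N_hw$. The class $x-\beta w$ satisfies the same conditions, with all $y_h=0$. The equation then shows that it is killed by every $N_h$. Thus
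\begin{equation}\label{eq:systematic}
x=\beta w+d\otimes\theta .
\end{equation}
If $x\in Z/2$ then $d\otimes\theta\in Z/2$. By Lemma \ref{lem:other}(3), $d$ lies in the group generated by $2$ and the special primes. As $\beta\theta=0$, this proves (1).

For (2), note that $\mathcal Y$ is a subquotient of $\bigoplus_{v\in S\cup P\cup\{\infty\}}H^1(\Q_v,M^0)$. A functional killing the image of $\Phi_0$ extends to a functional on this sum which kills all global classes. By Poitou--Tate duality it is given by a class $x^*\in\langle-1,S,P\rangle\otimes M/\theta$, orthogonal to the local conditions.

At $p\in P$, orthogonality to $u\otimes(\Ker N_{h(p)}\cap M^0)$ lets us lift $x^*$ to $M$ with $y_p^*\in I_p$. Then $y_p^*$ is the component of the functional at $p$. The remaining orthogonality says that $(y_p^*,B_py)=(N_{h(p)}z_p^*,y)$ for all $y\in I_p$. By Proposition \ref{prop:simple}(2), this means $N_{h(p)}z_p^*=(B_p+\epsilon_p)y_p^*$. These are the conditions above, with $\beta$ replaced by $\beta'=\beta+(-1)\otimes1$. The proof of \eqref{eq:systematic} shows that a structured $x^*$ lies in $\beta'M$ modulo $\theta$. Since $\beta'\theta=(-1)\otimes\theta$, there are at most $2^\mu$ possibilities.
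\end{proof}

\section{Independence of Legendre symbols}
The \emph{type} of a separated $t$ is the family $\tau=(\tau_h)$, where $\tau_h$ is the set of $j\geq j_0$ for which $h(t)$ has a prime factor $p_j\in D_j$. The sets $\tau_h$ are disjoint. The \emph{symbol vector} of $t$ lists $[\ell/p_j]$ for $\ell\in\{-1\}\cup S$, and $[p_{j'}/p_j]$ for $j<j'$. By quadratic reciprocity, the maps $\Phi_i$ are given by formulas in the type and the symbol vector. We use these formulas to define them for an arbitrary symbol vector.

Call $(j,j')$, or the corresponding pair of primes, \emph{free} if $j\geq\omega^3$, $j'\geq Cj$, and the two primes belong to disjoint forms. A \emph{flip} changes the symbol vector at some set of free pairs. It changes both $[p/p']$ and $[p'/p]$ for each pair in the set.

\begin{proposition}\label{prop:character}
There are $C,c>0$, depending only on $n$, with the following property. Let $\psi$ be a character of the space of symbol vectors of type $\tau$ which is nontrivial on the coordinate of some free pair. Then the sum of $\psi$ over the $t\in[-H,H]^n$ of type $\tau$ in the cell is $O(H^n\exp(-c\omega^3))$.
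\end{proposition}

We use the following standard form of van der Corput's inequality.

\begin{lemma}\label{lem:vdc}
Let $z$ be a random point of $\Z^d$, and let $v_1,\dots,v_s\in\Z^d$. Suppose that translation by $kv_i$, for $|k|\leq L$, changes the law of $z$ by at most $\varepsilon$ in total variation. Let $f,f_i:\Z^d\to[-1,1]$, with $f_i$ invariant under $v_i$. Then
\[
|\E\,ff_1\cdots f_s|^{2^s}\leq\E_k\,\E_z\prod_{\alpha\in\{0,1\}^s}f\Big(z+\sum_i\alpha_ik_iv_i\Big)+O_s(\varepsilon).
\]
Here the $k_i$ are independent, each the difference of two independent uniform integers in $[1,L]$.
\end{lemma}
\begin{proof}
Replace $z$ by $z+kv_1$ and average over $k\in[1,L]$. Cauchy--Schwarz in $z$ removes $f_1$, and replaces each other function $F(z)$ by $F(z)F(z+k_1v_1)$. Now use Jensen's inequality in $k_1$ and induction on $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:character}]
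Let $(j,j')$ be the free pair, with $j\in\tau_h$ and $j'\in\tau_{h'}$. Put $R=2^j$, $R'=2^{j'}$ and $L=\lfloor R^{1/3}\rfloor$. We may assume $R'\leq2H$. We show that the sum is $O(H^nR^{-c})$ for some $c>0$.

Use coordinates $(x,y,t'')$ on $\Z^n$, where $x=h(t)$, $y=h'(t)$, and $t''$ consists of $n-2$ of the $t_i$. The summand, including all conditions on $t$, is a product of $O_n(1)$ functions bounded by $1$. Each depends on one $t_i$, on one form, or on two forms. Let $F(x,y)$ be the product of the symbols in $\psi$ which join a prime of $x$ to a prime of $y$. It is taken to be zero unless $x$ and $y$ factor as the cell and $\tau$ prescribe.

Since $h$ and $h'$ are disjoint, their span contains no other element of $\cH$. Hence each remaining factor $f_i$ is invariant under an integer vector $(a_i,b_i,v_i'')$ of bounded size with $(a_i,b_i)\neq(0,0)$.

\emph{Step 1: splitting off $p_j$.} We have
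\[
F(x,y)=\sum_{px'=x}\chi(p,y)F_1(x',y).
\]
Here $\chi(p,y)$ collects the symbols involving $p$, and vanishes unless $p$ is a prime in $D_j$ and $y$ factors as prescribed. Choose integers $p\in[1,2R]$, $|x'|\leq2H/R$, $|y|\leq2H$ and $t''\in[-H,H]^{n-2}$ uniformly and independently. Our sum is
\[
\ll H^n\,\Big|\E\,\chi(p,y)F_1(x',y)\prod_if_i(px',y,t'')\Big| .
\]
Fix $x'$. As a function of $(p,y,t'')$, the factor $f_i$ is invariant under $(a_i,b_ix',x'v_i'')$. The factor $F_1$ is invariant under $(1,0,0)$, and we add it to the list with $(a,b)=(1,0)$. Let $s$ be the length of the list. Apply Lemma \ref{lem:vdc} with $\varepsilon\ll L/R$, and average over $x'$. It remains to bound the mean over $k$ of
\begin{equation}\label{eq:step1}
\E_{p,x',y}\prod_{\alpha\in\{0,1\}^s}\chi\Big(p+\sum_i\alpha_ik_ia_i,\ y+x'\sum_i\alpha_ik_ib_i\Big).
\end{equation}
Outside an event of probability $O(1/L)$, the vector $k$ has two properties. First, $\sum\alpha_ik_ib_i$ vanishes only if $\alpha$ is supported on $\{i:b_i=0\}$. Second, for these $\alpha$ the numbers $\sum\alpha_ik_ia_i$ are distinct. Fix such a $k$ and let $A$ be the set of these numbers. Then \eqref{eq:step1} has the form
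\[
\E_{p,x',y}\prod_{a\in A}\chi(p+a,y)\prod_eG_e(p,y+ex'),
\]
where $|G_e|\leq1$ and $e$ runs over $O_n(1)$ \emph{nonzero} integers of size $O(L)$.

\emph{Step 2: splitting off $p_{j'}$.} On the support of $\chi$ we can write $y=p'y'$ uniquely, with $p'$ a prime in $D_{j'}$. Then $\chi(q,y)$ is $\big(\frac{p'}q\big)$ times a bounded function of $(q,y')$. Choose integers $p'\in[1,2R']$ and $|y'|\leq2H/R'$ uniformly. The last average is
\[
\ll\E_{p,y'}\,\lambda(p)\,\Big|\E_{p',x'}\,\lambda'_{y'}(p')\prod_{a\in A}\Big(\frac{p'}{p+a}\Big)\prod_eG_e(p,p'y'+ex')\Big| .
\]
Here $\lambda$ is the indicator function of all the $p+a$ being primes in $D_j$, and $\lambda'_{y'}$ is that of $p'$ being a prime in $D_{j'}$ with $|p'y'|\leq2H$.

For fixed $p$ and $y'$, the factor $G_e$ is invariant under translation of $(p',x')$ by $(e,-y')$. Apply Lemma \ref{lem:vdc} again, with $\varepsilon\ll L^2R/R'$. Outside an event of probability $O(1/L)$, the resulting shifts of $p'$ form a set $A'$ of distinct integers of size $O(L^2)$. Fix $y'$ and $A'$, and put $Q(X)=\prod_{a'\in A'}(X+a')$. It remains to bound
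\[
\E_{p,p'}\,\lambda(p)\lambda''(p')\prod_{a\in A}\Big(\frac{Q(p')}{p+a}\Big),\qquad|\lambda''|\leq1 .
\]

\emph{Step 3: complete sums.} By Cauchy--Schwarz in $p'$, the square of this is at most
\[
\E_{p,\tilde p}\,\lambda(p)\lambda(\tilde p)\,\Big|\E_{p'}\prod_{a\in A}\Big(\frac{Q(p')}{(p+a)(\tilde p+a)}\Big)\Big| .
\]
For all but a proportion $O(1/R)$ of the pairs $(p,\tilde p)$, the primes $p+a$ and $\tilde p+a$ are all distinct. The polynomial $Q$ is separable modulo each of them, since $L^2=o(R)$. By Weil's bound, the mean over a full period is $O(R^{-1/2})$. The period is at most $(2R)^{2^{s+1}}$, and this is at most $R'/R$ if $C=2^{s+2}+1$. So the whole expression is $O(R^{-1/2})$. Every error term was a negative power of $R$, and we squared $O_n(1)$ times. The proposition follows.
\end{proof}

\begin{lemma}\label{lem:flip}
Let $f$ be a function of the type and the symbol vector, with values in $[0,1]$, and let $\bar f$ be its average over all flips. Then the sums of $f$ and of $\bar f$ over the regular $t$ in the cell differ by $o(H^n)$.
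\end{lemma}
\begin{proof}
By Lemma \ref{lem:regular} we may sum instead over all separated $t$ with $\#P\leq2\omega\#\cH$. For these there are $\exp(O(\omega^2))$ pairs $(\tau,\psi)$. The Fourier expansion of $f-\bar f$ involves only characters to which Proposition \ref{prop:character} applies, with coefficients bounded by $1$.
\end{proof}

\section{Moments}

\subsection{Unlinked families}
Fix $m\geq1$. Let $V=\F_2^m\times\F_2^m$, with the quadratic form $q(y,w)=y\cdot w$. Orthogonality in $V$ refers to the polar form of $q$. A family of nonempty sets $\Lambda_h\subset I_h\otimes V$ is \emph{unlinked} if
\begin{equation}\label{eq:unlinked}
q(\pi_{h'}\zeta+\pi_h\zeta')=0
\end{equation}
for all disjoint $h,h'$ and all $\zeta\in\Lambda_h$, $\zeta'\in\Lambda_{h'}$.

\begin{lemma}\label{lem:unlinked}
An unlinked family satisfies $\prod_h\#\Lambda_h\leq2^{m(2g-2)\#\cH}$. If equality holds, there is a subspace $U=U^\perp$ of $V$ such that each $\Lambda_h$ is a coset of $I_h\otimes U$.
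\end{lemma}
\begin{proof}
For disjoint $h,h'$ put $A=\pi_{h'}\Lambda_h$ and $A'=\pi_h\Lambda_{h'}$. Let $U$ and $U'$ be the spans of $A-A$ and $A'-A'$. Summing four instances of \eqref{eq:unlinked} gives $U\perp U'$, so $\#A\cdot\#A'\leq2^{2m}$. If equality holds, then $A$ and $A'$ are cosets and $U'=U^\perp$. Moreover $q$ then vanishes on a coset of $U+U'$, so $U+U'$ is isotropic. Hence $U=U'=U^\perp$. Call this space $U_{hh'}$.

If $\mathcal B$ is a set of forms disjoint from $h$ for which the $\pi_{h'}$ form a basis of $I_h^*$, then
\begin{equation}\label{eq:basis}
\#\Lambda_h\leq\prod_{h'\in\mathcal B}\#\pi_{h'}\Lambda_h .
\end{equation}
We average over $\mathcal B$, as in Shearer's inequality. By symmetry each form disjoint from $h$ lies in the same number of sets $\mathcal B$. So $\log_2\#\Lambda_h$ is at most $2g-2$ times the mean of $\log_2\#\pi_{h'}\Lambda_h$ over $h'$. Summing over $h$ and using the first paragraph gives the bound.

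Suppose equality holds. Then it holds for every disjoint pair and in every instance of \eqref{eq:basis}. So, in the coordinates given by any $\mathcal B$, the set $\Lambda_h$ is a coset of $\prod_{h'\in\mathcal B}U_{hh'}$. Let $h_1,h_2,h_3$ be disjoint from $h$, with index pairs forming a triangle. Then $h_1$ and $h_2$ lie in a common $\mathcal B$, and $\pi_{h_3}=\pi_{h_1}+\pi_{h_2}$. Thus $U_{hh_3}=U_{hh_1}+U_{hh_2}$, and the three spaces are equal since they have the same dimension. It follows that $U_{hh'}$ depends only on $h$. It is symmetric in $h$ and $h'$, and the disjointness graph is connected for $n\geq5$. So it is constant.
\end{proof}

\subsection{The average over flips}
Call an $m$-tuple of classes \emph{independent} if no nontrivial linear combination of them is structured.

\begin{proposition}\label{prop:moment}
Let $t$ be regular and let $i_1,\dots,i_m\in\{0,1\}$. Averaged over all flips, the number of independent tuples $(x^1,\dots,x^m)$ with $\Phi_{i_k}(x^k)=0$ for all $k$ is at most $2^{m(\mu-\delta)}+o(1)$, uniformly in $t$.
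\end{proposition}
\begin{proof}
The number of such tuples is
\[
(\#\mathcal Y)^{-m}\sum_{x\text{ independent}}\ \sum_{w\in(\mathcal Y^*)^m}(-1)^{\sum_kw^k\Phi_{i_k}(x^k)} .
\]
Let $\zeta_p=((y_p^k)_k,(w_p^k)_k)\in I_p\otimes V$. Let $p,p'$ be a free pair, on forms $h,h'$. By \eqref{eq:B} and \eqref{eq:row}, flipping it adds $N_hy_{p'}+N_{h'}y_p$ to the components of $\Phi_i(x)$ at $p$ and at $p'$, and changes nothing else. By \eqref{eq:disjoint}, the exponent changes by $q(\pi_{h'}\zeta_p+\pi_h\zeta_{p'})$. Averaging over flips therefore restricts the sum, formed with the true symbols of $t$, to those $(x,w)$ for which this vanishes at every free pair.

For such $(x,w)$, let $\Lambda_h$ be the set of values taken by $\zeta_p$ at more than $\eta\omega$ large primes $p\mid h(t)$. By (R2), every large prime $p\mid h(t)$ forms a free pair with some prime taking any given value in $\Lambda_{h'}$, for $h'$ disjoint from $h$. So $(\Lambda_h)$ is unlinked, and remains so after adjoining the value $\zeta_p$ at any one large prime.

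By (R1), the number of $(x,w)$ giving a fixed family is at most $2^{o(\omega)}\prod_h(\#\Lambda_h)^\omega$. Also $(\#\mathcal Y)^m=2^{m(2g-2)\omega\#\cH+o(\omega)}$. Hence the families with strict inequality in Lemma \ref{lem:unlinked} contribute $o(1)$, even when summed in absolute value. A family attaining equality cannot be enlarged, so for it $\zeta_p\in\Lambda_{h(p)}$ at every large $p$.

Up to $o(1)$, we are left with a sum over the boundedly many extremal families. For each we sum over all $(x,w)$, with $x$ independent, such that $\zeta_p\in\Lambda_{h(p)}$ for all large $p$. Even without the independence condition, there are only $2^{o(\omega)}(\#\mathcal Y)^m$ such terms. Let $U$ be as in Lemma \ref{lem:unlinked}.

If $U$ does not project onto the first factor of $V$, then some nontrivial combination of the $x^k$ is structured, and the sum is empty. Otherwise $U=\{(y,Ay)\}$ for a symmetric matrix $A$. The $y_p^k$ then vary freely, and the dependent tuples form a proportion $2^{-c\omega}$ for some $c>0$. So we may drop the independence condition.

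Suppose $A\neq0$, and fix all coordinates except those at large primes. The exponent is a quadratic polynomial in the $y_p^k$. Its polar form is $A\otimes(\Psi+\Psi^{\mathrm t})$, where, summing over large primes,
\[
\Psi(w,y)=\sum_{p\neq p'}[p'/p]\langle w_p,y_{p'}\rangle+\sum_p(w_p,B_py_p).
\]
Each $I_p$ is isotropic for $\langle\,,\rangle$. So quadratic reciprocity and Proposition \ref{prop:simple}(2) give
\[
\Psi(w,y)+\Psi(y,w)=\Big\langle\sum_p\epsilon_pw_p,\sum_p\epsilon_py_p\Big\rangle+\sum_p\epsilon_p(w_p,y_p).
\]
By (R1) this has rank at least $\omega/3-\dim M$. If a quadratic polynomial $f$ over $\F_2$ has polar form of rank $\varrho$, then $|\E(-1)^f|\leq2^{-\varrho/2}$. So these families contribute $o(1)$.

Finally suppose $A=0$. Then every $w^k$ is structured and $x$ is unrestricted. The sum over $x$ vanishes unless every $w^k$ kills the image of $\Phi_0$, and it then has absolute value $(\#\mathcal X_0)^m$. By Proposition \ref{prop:structured}(2) and \eqref{eq:excess}, all these families together contribute at most $2^{m\mu}2^{-m\delta}$.
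\end{proof}

\section{Finiteness for most curves}\label{sec:proofs}

\begin{lemma}\label{lem:special}
If $\ell$ is special, then $J$ has potentially totally toric reduction at $\ell$. If moreover $g=2$, the branch points form three pairs lying in disjoint discs of $\mathbb P^1(\Q_\ell)$. For $\nu=1$, the set of $t$ with $s(t)>0$ has upper density less than $0.005$ when $n=5$, and its upper density tends to $0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
A generator $\sigma$ of tame inertia is quasi-unipotent and is $1$ modulo $2$ on $T$, so its eigenvalues are $\pm1$. Those of $(\sigma-1)/2$ are $0$ and $-1$, which are distinct modulo $2$. Hence $T$ is an orthogonal sum $T_+\oplus T_-$, and $\sigma=\pm(1+N)$ on $T_\pm$ with $N^2=0$ \cite{SGA}. If the potential toric rank is less than $g$, then in one summand $\Ker N$ contains $a,a'$ with $\langle a,a'\rangle=1$. Then $a\wedge a'$ is an invariant of odd trace.

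Let $g=2$. If both summands are nonzero, $\wedge^2T_+$ contains an invariant of odd trace. Otherwise write $N=2^kN'$ with $N'$ primitive. Each $a\wedge N'a$ is invariant, so at a special prime $\langle a,N'a\rangle$ is always even. This form is proportional to the length form on $H_1$ of the dual graph of the stable reduction. The length form is diagonal unless that graph is a theta graph, which happens exactly for the stated configuration \cite{DDMM}.

Good primes and simple primes are not special. So the $t$ having a special prime greater than $K$ have upper density $O_n(1/K)$, and it suffices to sum $\ell$-adic measures. For $n=5$ there are $15$ pairings of the branch points. After relabelling, the condition for one of them is
\[
v_\ell(t_1-t_2),\ v_\ell(t_3-t_4)>v_\ell(t_1-t_3)>v_\ell(t_1-t_5).
\]
This has measure $(1-\ell^{-1})^2\sum_{0\leq i<j}\ell^{-i-3j-2}\leq\ell^{-5}$. We have $15\sum_{\ell\equiv1(4)}\ell^{-5}<0.005$.

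Now let $n\geq6$. Totally toric reduction requires that at most two residues modulo $\ell$ occur an odd number of times among the $t_i$. Fix all but six of the $t_i$. At most eight residues can occur an odd number of times among the fixed ones, and the other six $t_i$ can then use at most four further residues. So the measure is $O(\ell^{-2})$, uniformly in $n$.

It remains to show that the measure tends to $0$ for fixed $\ell$. Choose $k$ with $\ell^k\leq n<\ell^{k+1}$. Count the classes modulo $\ell^k$ containing exactly three $t_i$, these being distinct modulo $\ell^{k+1}$. Each such class gives an elliptic component in the stable reduction. The count has mean $\gg_\ell n$. Changing one $t_i$ changes it by at most $2$, so its variance is $O(n)$. Hence it vanishes with probability $O_\ell(1/n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a cell, contained in the given residue class if there is one. Let $\mathcal N$ be the number of independent tuples of zeros, summed over the $2^m$ choices of $(i_k)$. Suppose $t$ is regular and $b(X_t)\geq s(t)+m$. By \eqref{eq:Z} and Proposition \ref{prop:structured}(1), counting independent tuples in $Z/2$ gives
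\[
\mathcal N\geq\prod_{i=0}^{m-1}2^{\mu+1}(2^m-2^i)=2^{m(\mu+1)}\#\GL_m(\F_2).
\]
Let $f$ be the indicator function of this inequality. By Markov's inequality and Proposition \ref{prop:moment}, for regular $t$ we have
\[
\bar f\leq\frac{2^m\,2^{m(\mu-\delta)}}{2^{m(\mu+1)}\#\GL_m(\F_2)}+o(1)=\frac{2^{-m\delta}}{\#\GL_m(\F_2)}+o(1).
\]
Apply Lemma \ref{lem:flip}, sum over cells, and let $H\to\infty$ and then $j_0\to\infty$. By Lemma \ref{lem:regular} this proves the bound.

If $g$ is odd then $s(t)=0$, because $\tr\theta=g$. The other assertions follow from Lemmas \ref{lem:special} and \ref{lem:criterion}, since $\wedge^2V_2J$ is unchanged by quadratic twists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Here $\delta=2$. By Theorem \ref{thm:main} and Lemma \ref{lem:special}, the $t$ with $b(X_t)\geq2$ have upper density at most $\frac1{96}+0.005<0.02$. Those with $b(X_t)\geq1$ have upper density at most $\frac14+0.005<0.26$. Now apply Lemma \ref{lem:criterion}.
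\end{proof}

\section{Examples}
In this section $n=6$ and $\nu=2$, so that $\delta=2$, $\mu=5$ and $\#\cH=30$.

\subsection{A family of rank at least two}
\begin{proof}[Proof of Theorem \ref{thm:rank}(1)]
Let $\Delta_\infty$ be the difference of the two points of $X_t$ at infinity, and let $\Delta_0$ be the difference of the points $(0,\pm t_1\cdots t_6)$. Neither is torsion over $\Q(t)$. Otherwise, by specialisation, the difference of every point of a complex genus two curve and its conjugate would be torsion. The substitution $t_1\mapsto-t_1$ fixes $\Delta_\infty$ and negates $\Delta_0$, so they are independent.

By N\'eron's specialisation theorem they remain independent outside a thin set, which has $O(H^{11/2}\log H)$ points in $[-H,H]^6$ \cite[\S\S11.1, 13.1]{Ser}. The claim about $\rho$ follows from Proposition \ref{prop:simple}(3) and Lemma \ref{lem:regular}.

If $t\equiv(\ell^5,\ell^4,\dots,1)\bmod\ell^6$, then $\ell$ is not special, by Lemma \ref{lem:special}. Impose this for all odd $\ell\leq K$. The $t$ with $s(t)>0$ then have relative upper density $O(1/K)$. For large $K$ the proof of Theorem \ref{thm:two} applies in this class.
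\end{proof}

\subsection{Curves of rank two or three}
We now prove Theorem \ref{thm:rank}(2), by descending on $\mathbb M=J[2]\oplus M$. Put $\mathbb I_h=\F_2v_h\oplus I_h$, with $(v_h,v_h)=1$. Formula \eqref{eq:B}, Proposition \ref{prop:simple}(1) and Lemma \ref{lem:other}(2) hold for $T$ with the same proofs, the last applied to the local Kummer images.

Let $S$ be the set of primes up to $11$, and let $t^0=(5^5,5^4,\dots,1)$. No prime of $S$ is special for $t^0$. Fix a cell around $t^0$, with $\Gamma_v=\Gamma_v(t^0)$, on which the Kummer images at $S\cup\{\infty\}$ lie in those for $t^0$. We impose one local condition at $S\cup\{\infty\}$. On $J[2]$ it is the product of these Kummer images. On $M$ it consists of the $(x_v)$ for which some $a$ satisfies $(x_v,a)\in\Gamma_v$ for all $v$. This contains $\bigoplus L_v$ with index at most $2$.

A \emph{label} for a prime $p\notin S$ is a form $h$, together with a vector $\gamma=([h'(t)/p])_{h'\neq h}$ arising from some $t$ for which $p$ is simple with $h(p)=h$. It determines $B_p$, and hence a local condition at $p$. By Weil's bound, for large $p$ every $\gamma$ respecting the relations between partners occurs.

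Changing $\gamma$ on a pair of partners adds the identity to $B_p$, by \eqref{eq:triangle}. Changing it on a disjoint form $h'$ adds $\pi_{h'}\otimes\pi_{h'}$ to the bilinear form $(y',B_py)$ on $I_h$, and nothing on $\F_2v_h$. Hence this bilinear form can be changed by any symmetric form, independently on the two summands of $\mathbb I_h$.

For a finite set $P$ of labelled primes, let $\Sel_P\subset\langle-1,S,P\rangle\otimes\mathbb M$ be the subgroup cut out by these conditions.

\begin{lemma}\label{lem:lower}
There is a set $P$ with $\Sel_P\subset\{0,2\otimes\theta\}$.
\end{lemma}
\begin{proof}
If $d\otimes\theta\in\Sel_P$, then $d$ is an $S$-unit because $\theta\notin I_h$. So $d\in\{1,2\}$ by Lemma \ref{lem:other}(3). It therefore suffices to lower $\dim\Sel_P$ whenever one of its two summands contains a class $x$ not of the form $d\otimes\theta$.

The same summand of the dual Selmer group then contains a class $x^*$ not of this form. Indeed, by the Greenberg--Wiles formula, for $J[2]$ the two groups have equal dimension. For $M$ the dual group has dimension at least $\#S+\delta$, while its classes $d\otimes\theta$ have $d\in\langle-1,S\rangle$.

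The transpositions fixing $x$ define a partition of $\{1,\dots,6\}$ into at least two parts, and likewise for $x^*$. Some pair of indices is separated by both partitions. So there is an $h$ with $N_hx\neq0$ and $N_hx^*\neq0$. Choose a large prime $p$ at whose Frobenius both are nonzero, and give it the form $h$.

Work in either summand, and let $I$ be the corresponding summand of $\mathbb I_h$. Let $C$ and $C^*$ be the spaces of values of $N_hz_p$ on $\Sel_P$ and on its dual. Consider the classes satisfying the old conditions away from $p$, and having $y_p\in I$. By reciprocity, their $y_p$ form a subspace $A$ orthogonal to $C^*$. The element $N_hz_p$ defines a linear map $\varphi:A\to I/C$, and
\[
\dim\Sel_{P\cup\{p\}}=\dim\Sel_P-\dim C+\dim\Ker(\varphi+B_p:A\to I/C).
\]
Regard $\varphi+B_p$ as a bilinear form on $A\times C^\perp$. If its rank is not maximal, choose nonzero vectors in its left and right kernels, and a functional $f$ equal to $1$ on both. Adding $f\otimes f$ raises the rank. So we can choose the label to make the rank maximal in both summands. Each dimension then drops by at least $\min(\dim C,\dim C^*)$, which is positive in the summand containing $x$.
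\end{proof}

The Legendre symbols between the remaining prime factors of the $h(t)$ will be unknown. We add primes which make them irrelevant. A \emph{test} is a label $(h,\gamma)$, possible for primes $p\equiv1\bmod8$, such that the kernel of $B_p$ on $\mathbb I_h$ is a line $\F_2\lambda$. For such $p$ the term $\beta_0$ drops out of \eqref{eq:B}, and $B_p$ is self-adjoint. The test defines the functional
\[
y\longmapsto\sum_{h'\neq h}\gamma_{h'}\langle\lambda,y_{h'}\rangle\qquad\text{on }\bigoplus_{h'}\mathbb I_{h'} .
\]
Let $Y$ be the common kernel of these functionals. It splits according to the two summands of $\mathbb M$.

For each $h$, every nonzero $\lambda$ in either summand occurs in a test. Changing $\gamma$ on two pairs of partners gives another test with the same $\lambda$. Hence the elements of $Y$ satisfy the hypothesis of Lemma \ref{lem:rigid} in both summands. So the $M$-part of $Y$ has dimension at most $5$. An element of the $J[2]$-part is determined by the five common values attached to the forms $t_1-t_j$, together with $y_{t_1-t_2}$ and $y_{t_1+t_2}$. Indeed, if the five values vanish, the coefficient of $v_h$ in $y_h$ is constant on the forms of each sign. So the $J[2]$-part has dimension at most $7$.

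\begin{proof}[Proof of Theorem \ref{thm:rank}(2)]
Take $P$ as in Lemma \ref{lem:lower}. Choose tests $(h_i,\gamma^i)$, with kernel vectors $\lambda_i$, whose functionals $f_i$ are linearly independent and cut out $Y$. Attach them as labels to large primes $p_i\equiv1\bmod8$ which are squares modulo one another and modulo all odd primes in $S\cup P$.

Restrict $t$ to the cell, and to classes modulo $p^2$ realising all the labels. Then $h(t)=c_hq_h$, where $c_h$ is a fixed product of primes in $S\cup P\cup\{p_i\}$, and $q_h$ is prime to all of these. The $q_h$ are affine linear forms with pairwise non-proportional linear parts. They have no local obstruction at any other prime, as $t=(1,\dots,6)$ shows. By the theorem of Green, Tao and Ziegler \cite{GT,GTZ}, such a system takes prime values with the expected frequency. So the $q_h$ are distinct new primes for $\gg H^6/(\log H)^{30}$ values of $t\in[-H,H]^6$.

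For such $t$, let $x$ satisfy all the local conditions, including those at the $q_h$. Write
\[
x=x_0+\sum_ip_i\otimes y_i+\sum_hq_h\otimes y_h,\qquad x_0\in\langle-1,S,P\rangle\otimes\mathbb M .
\]
For $h\neq h_i$ we have $[p_i/q_h]=[q_h/p_i]=\gamma_h^i$. So the condition at $p_i$ is
\[
N_{h_i}\sum_{h\neq h_i}\gamma_h^iy_h=B_{p_i}y_i .
\]
Pairing with $\lambda_i$ shows that $(y_h)\in Y$.

Suppose that all $y_h$ vanish. Then $y_i=e_i\lambda_i$ with $e_i\in\F_2$. Each $p_i$ is a square at all places of $S\cup P\cup\{\infty\}$, so $x_0\in\Sel_P$. The condition at $q_h$ is then $N_h\sum_{i:h_i\neq h}e_i\gamma_h^i\lambda_i=0$. Taken over all $h$, this says that $\sum_ie_if_i=0$. So every $e_i$ vanishes, and $x\in\{0,2\otimes\theta\}$.

It follows that $4+r=\dim J(\Q)/2\leq7$, and by \eqref{eq:Z} that $6+b(X_t)=\dim Z/2\leq6$. Thus $r\leq3$ and $b(X_t)=0$, and $X_t(\Q_2)_2$ is finite by Lemma \ref{lem:criterion}. Proposition \ref{prop:simple}(3) gives $\rho(J_{\overline\Q})=1$. Removing the thin set on which $r<2$ leaves $\gg H^6/(\log H)^{30}$ values of $t$, too many to lie on a hypersurface. Finally, the family dominates the moduli space of genus two curves.
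\end{proof}

\subsection{Future developments}
The quantities $2^{-m\delta}$ are the moments of the kernel of a large random matrix over $\F_2$ with $\delta$ more rows than columns. One should therefore not expect a first $2$-descent to prove $b(X_t)=0$ for $100\%$ of $t$ in a fixed genus. That would seem to require descents modulo all powers of $2$, as in \cite{Smi}. For polynomials which do not split, one would also need statistical control of the $2$-class groups of the fields generated by pairs of roots. We prove neither here.

\end{document}
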